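# Directional Transience Is Enough: Condition (T) for Random Walk in Random Environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sznitman's condition $(T)$ asks that a random walk in random environment leave long slabs through their back with exponentially small probability. We prove that for i.i.d. environments it is equivalent to almost sure transience in a single direction, in two cases: every elliptic environment on $\mathbb Z^2$, and every uniformly elliptic environment on $\mathbb Z^d$, $d\ge3$. The planar case needs no moment assumption. The case $d\ge 3$ builds on a crossing estimate from the recent solution of the ballisticity conjecture. In all dimensions $d\ge2$, we also show that ellipticity and polynomial decay of any degree above $2d$ imply $(T)$. As an application, we decide which planar Dirichlet environments with nonzero drift are ballistic.

## 1 Introduction and statement of the main result Theorem 1.3 (Transience is enough)

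### 1.1 Introduction

A random walk in random environment (RWRE) is a Markov chain on $\mathbb Z^d$ whose transition probabilities are sampled once and then kept fixed. For $d\ge2$, most limit theorems for walks with a preferred direction start from a ballisticity condition. This is a bound on the probability of travelling far against that direction.

Berger, Drewitz and Ramírez [BDR14] showed that a polynomial bound of high degree improves itself to a stretched exponential one. We ask how far the hypothesis can be lowered and the conclusion raised. The weakest possible hypothesis is directional transience with no rate, and the best possible rate is exponential.

### 1.2 Basic notation and known results

An environment $\omega$ assigns to each $x\in\mathbb Z^d$ a probability vector $\omega(x,\cdot)$ on the $2d$ unit steps, called the row at $x$. Throughout, the rows are i.i.d. under $\mathbb P$. We consider two ellipticity assumptions.

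**(E)** $\min_e\omega(0,e)>0$ almost surely.

**(UE)** $\min_e\omega(0,e)\ge\kappa$ almost surely, for some $\kappa>0$.

Write $P_{x,\omega}$ for the quenched law of the walk $(X_n)$ started at $x$, and $P_x=\mathbb E P_{x,\omega}$ for the averaged law. For $l\in\mathbb S^{d-1}$ put
$$A_l=\{X_n\cdot l\to\infty\},\qquad H^l_u=\inf\{n\ge0:X_n\cdot l\ge u\}.$$
The walk is *transient* in direction $l$ if $P_0(A_l)=1$. It is *ballistic* in that direction if $\liminf X_n\cdot l/n>0$ almost surely.

**Definition 1.1.** Let $\gamma\in(0,1]$ and $M>0$. Condition $(T)_\gamma|l$ holds if
$$\limsup_{L\to\infty}L^{-\gamma}\ln P_0\big(H^{-l'}_{bL}<H^{l'}_L\big)<0$$
for all $b>0$ and all $l'$ in a neighbourhood of $l$. Condition $(\mathcal P^*)_M|l$ holds if the same probabilities are $o(L^{-M})$. We write $(T)$ for $(T)_1$, and $(T')$ for the validity of $(T)_\gamma$ for all $\gamma<1$.

Under (UE), Sznitman [Szn01, Szn02] derived ballisticity and an invariance principle from $(T')$. The main theorem of [BDR14] obtains $(T')$ from $(\mathcal P^*)_M$, or from a version on finite boxes, when $M>15d+5$. Guerra and Ramírez [GR20] proved that $(T')$ implies $(T)$, and Guerra [Gue20] lowered the degree to $M>d-1$. Recently, OpenAI [Ope26a] proved under (UE) that transience implies ballisticity. The theorem stated there is a law of large numbers and does not include $(T)$.

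Less is known without (UE). Campos and Ramírez [CR14] obtain $(T')$ from polynomial decay of degree at least $15d+5$, provided the transition probabilities have a finite negative moment. Local traps can make a transient walk sub-ballistic, but they need not push it backwards. This suggests the following statement.

**Conjecture 1.2.** Let $d\ge2$ and assume (E). If $P_0(A_l)=1$, then $(T)|l$ holds.

With (UE) and transience in an open set of directions, this is called the strong form of the ballisticity conjecture in [Gue20].

### 1.3 Main result

**Theorem 1.3 (Transience is enough).** *Assume either that*

*(a) $d=2$ and (E) holds, or*

*(b) $d\ge3$ and (UE) holds.*

*Then, for every $l\in\mathbb S^{d-1}$, condition $(T)|l$ holds if and only if $P_0(A_l)=1$.*

The next theorem removes uniform ellipticity from the result of [BDR14], with no moment condition in its place. Complete $l$ to an orthonormal basis $l,l_2,\dots,l_d$ and let
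$$B(L,\widetilde L)=\{x\in\mathbb Z^d:\ -2L<x\cdot l<L,\ |x\cdot l_j|<\widetilde L\text{ for }j\ge2\}.$$
The exit time from a set $B$ is denoted by $T_B$.

**Theorem 1.4 (Effective criterion for elliptic environments).** *Let $d\ge2$ and $M>2d$, and assume (E). There is $L_0=L_0(d,M,\mathbb P)$ with the following property. If*
$$P_0\big(X_{T_{B(L,\widetilde L)}}\cdot l<L\big)\le\widetilde L^{-M}\tag{1.1}$$
*for some $L\ge L_0$ and $\widetilde L\in[L,L^4]$, then $(T)|l$ holds and $P_0(A_l)=1$. The same conclusions follow from $(\mathcal P^*)_M|l$.*

Theorem 1.3(a) and Theorem 1.4 use no result of [Ope26a]. Theorem 1.3(b) is a short deduction from Theorem 1.4 and the main estimate of that preprint, quoted below as Theorem 2.4. We do not settle Conjecture 1.2 for $d\ge3$ without (UE). In that case Theorem 1.4 reduces it to a polynomial bound.

By the zero–one laws of [ZM01] and [Ope26b], the hypothesis $P_0(A_l)=1$ in Theorem 1.3 can be weakened to $P_0(A_l)>0$. Combining the theorem with [Szn01] and [RS09] gives the following.

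**Corollary 1.5.** *Let $d\ge2$ and assume (UE). Transience, ballisticity and all the conditions $(T)_\gamma$, $\gamma\in(0,1]$, are equivalent in each direction. They imply the averaged and the quenched invariance principle.*

In a Dirichlet environment the rows have a Dirichlet law with parameters $\alpha_e>0$. It satisfies (E) but not (UE). Put $\kappa_\alpha=2\sum_e\alpha_e-\max_e(\alpha_e+\alpha_{-e})$.

**Corollary 1.6.** *A Dirichlet environment on $\mathbb Z^2$ with $\sum_e\alpha_e e\ne0$ satisfies $(T)$ in the direction of this vector. The walk is ballistic if and only if $\kappa_\alpha>1$. It satisfies the averaged invariance principle if $\kappa_\alpha>2$.*

*Proof.* The walk is transient in that direction by [Tou15], so Theorem 1.3(a) gives $(T)$. Theorems 2 and 3 of [BRS16] then give the assertions for $\kappa_\alpha>1$ and $\kappa_\alpha>2$. The speed is zero for $\kappa_\alpha\le1$ by [Tou09]. ∎

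Bouchet, Ramírez and Sabot [BRS16] conjectured $(T')$ for all Dirichlet environments with nonzero drift. The corollary proves the planar case. For $d\ge3$, ballisticity was characterised by Sabot [Sab13].

### 1.4 Some further notation

The *height* of $x$ is $t(x)=x\cdot l$. We write $H_u=H_u^l$, and $H_A$ for the entrance time into a set $A$. Put
$$D=\inf\{n:t(X_n)<t(X_0)\},\qquad p=P_0(D=\infty).$$
Transience implies $p>0$, because the height then attains its minimum. Positive constants $c,C$ may change from line to line.

We use two standard facts. First, conditionally on an initial piece of the trajectory, the rows at sites from which the walk has not yet stepped are i.i.d. with their original law. We call these sites *fresh*.

For the second, call two sites $*$-adjacent if their $\ell^\infty$-distance is one. For finite $K\subset\mathbb Z^d$, let $\partial K$ consist of the sites that are $*$-adjacent to $K$ and are joined to infinity by a nearest-neighbour path avoiding $K$. By [Kes86, Lemma 2.23] (see also [Tim13]),
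$$K\text{ finite and }*\text{-connected}\ \Longrightarrow\ \partial K\text{ is nearest-neighbour connected}.\tag{1.2}$$

## 2 Proof of Theorem 1.3 (Transience is enough)

### 2.1 Auxiliary results (Propositions 2.2 and 2.3)

Let $\Phi$ be an invertible linear map of $\mathbb R^d$ whose first coordinate is a positive multiple of $t$. For $z\in\mathbb Z^d$ and an integer $R\ge3$, define the *cell* $C_z$ and its neighbourhood $V_z$ by
$$C_z=\{x\in\mathbb Z^d:\Phi x\in z+[0,1)^d\},\qquad V_z=\{x\in\mathbb Z^d:\|\Phi x-z\|_\infty<R\}.$$
We call $\Phi$ *admissible* if all cells are nonempty and $\|\Phi e\|_\infty\le1$ for every unit step $e$. Put
$$U_k=\{x:(\Phi x)_1\ge k\},\qquad w_1=e_1,\qquad w_i=e_1+e_i\quad(2\le i\le d).$$

**Definition 2.1.** The cell $z$ is *$(\eta,\theta)$-good* if, for every $x\in C_z$,
$$P_{x,\omega}\big(H_{U_{z_1+1}}<T_{V_z}\big)\ge1-\eta,\tag{2.1}$$
$$P_{x,\omega}\big(H_{C_{z+w_i}}<T_{V_z}\big)\ge\theta\qquad(1\le i\le d).\tag{2.2}$$
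Otherwise it is *bad*.

Thus, from a good cell, the walk is likely to advance and can be steered. Nothing is required of bad cells.

**Proposition 2.2 (Cell criterion).** *Let $d\ge2$ and $R\ge3$. There are $\eta=\eta(d,R)>0$ and $\varepsilon_0=\varepsilon_0(d,R)>0$ with the following property. Assume (E), and suppose that for some admissible $\Phi$ and some $\theta\in(0,1)$,*
$$\sup_z\mathbb P\big(z\text{ is not }(\eta,\theta)\text{-good}\big)\le\varepsilon_0\big(1+\ln(1/\theta)\big)^{-d}.\tag{2.3}$$
*Then $(T)|l$ holds and $P_0(A_l)=1$.*

**Proposition 2.3 (Planar cells are good).** *There is an absolute constant $R$ with the following property. Let $d=2$, assume (E) and $P_0(A_l)=1$, and let $\eta>0$. Then there are $\theta\in(0,1)$ and admissible maps $\Phi_h$ for which the left side of (2.3) tends to zero as $h\to\infty$ through powers of two.*

These propositions are proved in Sections 3 and 4. For Theorem 1.3(b) we also need the limiting-ray corollary and estimate (5), both stated in Section 2 of [Ope26a].

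**Theorem 2.4 ([Ope26a]).** *Let $d\ge2$, and assume (UE) and $P_0(A_l)=1$. Then $X_n/|X_n|$ converges almost surely to a deterministic $\hat v$ with $\hat v\cdot l>0$. Relabel the signed axes so that $\hat v\cdot e_1>0$. There is $\beta\in(0,1)$ such that*
$$\mathbb P\Big(P_{0,\omega}\big(H_N^{e_1}<H_1^{-e_1}\big)<N^{-\beta}\Big)$$
*decays faster than every power of $N$.*

### 2.2 Proof of Theorem 1.4 (assuming Proposition 2.2)

Take $R=4$ and $\Phi x=(x\cdot l/L,\ x\cdot l_2/\widetilde L,\dots,x\cdot l_d/\widetilde L)$. For $x\in C_z$, leaving $x+B(L,\widetilde L)$ through its front implies the event in (2.1). By (1.1), Markov's inequality and a union bound, (2.1) fails somewhere in $C_z$ with probability at most $C\widetilde L^{d-M}$.

Call a site *open* if all entries of its row are at least $\kappa$, and *closed* otherwise. By (E), we can choose $\kappa>0$ so small that the sizes of closed $*$-clusters have exponential tails. Outside an event of probability $\widetilde L^{-M}$, every closed cluster meeting $V_z$ then has at most $s=C\ln\widetilde L$ sites. For $L_0$ large, $s$ is much smaller than $L$.

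For each such cluster $K$, let $\hat K$ consist of $K$ and the sites it separates from infinity. These sets are nested or disjoint, and we keep the maximal ones. Join $x\in C_z$ to the centre of $C_{z+w_i}$ by a lattice path of length at most $C\widetilde L$ that follows the straight segment.

This path enters and leaves each $\hat K$ through $\partial K$, which is open and is connected by (1.2). Detouring along these boundaries gives an open path of length at most $Cs\widetilde L$ that stays in $V_z$ and ends in $C_{z+w_i}$. It starts at $x$ unless $x$ lies in some $\hat K$. In that case the walk reaches $\partial K$ almost surely, and the path can be started at any point of $\partial K$. Hence (2.2) holds with $\theta=\kappa^{Cs\widetilde L}$.

It follows that
$$\sup_z\mathbb P(z\text{ is bad})\,\big(1+\ln(1/\theta)\big)^d\le C\widetilde L^{2d-M}(\ln\widetilde L)^d.$$
This is below $\varepsilon_0$ for $L_0$ large, and Proposition 2.2 applies.

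Now assume $(\mathcal P^*)_M|l$. Fix a small $a>0$, put $\widetilde L=3L/a$, and let $l'$ range over $l$ and the vectors $(l\pm al_j)/\sqrt{1+a^2}$. Up to the exit from $B(L,\widetilde L)$ we have $X_n\cdot l'<5L$. At an exit other than through the front, $X_n\cdot l'\le-L$ for one of these $l'$. The left side of (1.1) is therefore at most $\sum_{l'}P_0(H_L^{-l'}<H_{5L}^{l'})=o(L^{-M})$, so (1.1) holds for large $L$. ∎

### 2.3 Proof of Theorem 1.3 (assuming Propositions 2.2 and 2.3)

Condition $(T)|l$ implies transience by Theorem 1.4. In case (a), the converse follows from Propositions 2.2 and 2.3.

In case (b), choose the axes as in Theorem 2.4. We verify (1.1) in direction $e_1$ for $B=B(L,L^3)$, with $L$ a large integer.

*The back.* Outside an event of superpolynomially small probability, the walk from every $x\in B$ has quenched probability at least $(3L)^{-\beta}$ of rising by $3L$ before going below $x$. Apply the Markov property at the first visits to the levels $0,-1,\dots,-2L+1$. The quenched probability of leaving $B$ through its back is then at most $(1-(3L)^{-\beta})^{2L}$.

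*The sides.* The following confinement argument also appears in [Ope26a]. For $u=\pm e_j$ with $j\ge2$, choose $A>0$ such that $l'=u+Ae_1$ satisfies $l'\cdot\hat v>0$. The walk is transient in direction $l'$, so $p'=P_0(X_n\cdot l'\ge0\text{ for all }n)>0$. By the limiting direction, with probability tending to one the walk rises by $3L$ before leaving the ball of radius $CL$.

When $X_n\cdot l'$ first reaches a given level, the half-space beyond $X_n$ is fresh. With conditional probability at least $p'/2$, the walk then leaves $B$ before $X_n\cdot l'$ grows by a further $CL$. An exit with $X_n\cdot u\ge L^3$ requires $X_n\cdot l'\ge L^3-CL$, and so has probability at most $e^{-cL^2}$.

Theorem 1.4 now gives $(T)|e_1$. By [Szn02, Theorem 1.1], under (UE) condition $(T)$ in one direction implies $(T)$ in every direction having positive inner product with $\hat v$. This includes $l$. ∎

## 3 Proof of Proposition 2.2 (Cell criterion)

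We dominate the walk by a Markov chain on cells and apply a Peierls argument to the spanning forests of that chain. Distances between cells are measured in $\ell^\infty$. A set is *$r$-connected* if it is connected by steps of length at most $r$. Put $\rho=R+d$ and $\rho'=4d\rho$. For a large integer $n$, let
$$\Lambda=\{z:|z_1|<n,\ |z_i|<16\rho'n\text{ for }i\ge2\},\qquad s_0=n/(4\rho').$$
Constants depend only on $d$ and $R$, except in bounds of the form $Ce^{-cn}$ and in Section 3.4.

### 3.1 Dead cells and blocks

Declare all cells outside $\Lambda$ *live*. Working downwards from the top, declare $z\in\Lambda$ live if it is good and some $z+w_i$ is live. The remaining cells are *dead*.

For a $2\rho$-connected component $K$ of dead cells, its *block* $N(K)$ is the set of live cells within distance $\rho$ of $K$. Distinct blocks are disjoint. A live cell in no block is *free*.

**Lemma 3.1.** *Each block $N(K)$ is $\rho'$-connected. Moreover, $K$ contains at least $|N(K)|/c_1$ bad cells within distance one of $N(K)$, where $c_1=c_1(d,R)$.*

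*Proof.* The vectors $w_i$ form a basis of $\mathbb Z^d$. In this proof, adjacency and $*$-adjacency refer to that basis.

Split $K$ into $*$-connected components $K_j$. The $*$-neighbours of $K_j$ are live and belong to $N(K)$. Every live cell is joined to infinity through live cells, so these neighbours form $\partial K_j$. This set is connected by (1.2).

Cells at distance $r$ are joined by a path of at most $2dr$ steps. Hence every cell of $N(K)$ is within $2d\rho$ of the outer endpoint of an edge leaving $K$. Also, if $K_i$ and $K_j$ are within $2\rho$ of each other, their boundaries are within $\rho'$. This proves connectivity. It also bounds $|N(K)|$ by a constant times the number of edges leaving $K$.

Since $K$ is finite, as many edges leave it in direction $-w_i$ as in direction $w_i$. An edge leaving in direction $w_i$ starts at a bad cell, since otherwise that cell would be live. ∎

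For $\delta\in(0,1)$, let $G_n$ be the following event: for every $\rho'$-connected set $S$ in the $\rho$-neighbourhood of $\Lambda$ with $|S|\ge s_0$, at most $\delta|S|$ bad cells lie within distance one of $S$.

**Lemma 3.2.** *There is $c_2=c_2(d,R)>0$ such that $\sup_z\mathbb P(z\text{ is bad})\le c_2\delta^d$ implies $\mathbb P(G_n^c)\le Ce^{-cn}$.*

*Proof.* This is a greedy lattice animal estimate (compare [CGGK93]). Suppose that a set $S$ of size $s$ violates the condition. Then $k=\lceil\delta s/(2R)^d\rceil$ of the bad cells near $S$ lie in one residue class modulo $2R$. Cells in one class have independent states.

Order these $k$ cells along a tour of a spanning tree of $S$. Their successive increments have total $\ell^1$-length at most $Cs$. There are at most $Cn^d(Cs/k)^{dk}\le Cn^d(C/\delta)^{dk}$ such sequences. For small $c_2$, the probability is therefore at most $Cn^d2^{-k}$. Now sum over $s\ge s_0$. ∎

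### 3.2 A Markov chain on cells

Let $Q=\{x:(\Phi x)_1>-n-R,\ |(\Phi x)_i|<16\rho'n+R\text{ for }i\ge2\}$, and put
$$f(x)=P_{x,\omega}(T_Q<H_{U_n}),\qquad \bar f(z)=\max_{x\in C_z}f(x).$$
The function $f$ vanishes on $U_n$ and is subharmonic on $Q$. Note that $V_z\subset Q$ for $z\in\Lambda$.

For each dead component $K$, choose $z_K\in N(K)$ maximising $\bar f$. By (E), the walk leaves the cells of $K$ almost surely, and it then lies in a cell of $N(K)$. Thus $\bar f\le\bar f(z_K)$ on $K$.

For live $z\in\Lambda$, define a transition law $q(z,\cdot)$ as follows. Start the walk at a maximiser of $f$ in $C_z$. With probability $1-d\eta$, stop it at $H_{U_{z_1+1}}\wedge T_{V_z}$. With probability $\eta$ for each $i$, stop it at $H_{C_{z+w_i}}\wedge T_{V_z}$. Record the cell in which it stops, replacing a cell of a dead component $K$ by $z_K$. Cells outside $\Lambda$ are absorbing. Optional stopping gives
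$$\bar f(z)\le\sum_{z'}q(z,z')\bar f(z').\tag{3.1}$$
Every jump has length at most $\rho$, except for jumps from a cell of $N(K)$ to $z_K$.

If $z$ is free, (2.1) gives
$$q\big(z,\{z':z_1'\le z_1\}\big)\le(d+1)\eta.\tag{3.2}$$
Assume $(d+1)\eta\le1/2$. For each live $z\in\Lambda$ we can then choose a live cell $\pi(z)$ with $\pi(z)_1>z_1$ and
$$q(z,\pi(z))\ge\begin{cases}c_3:=\frac12(2\rho+1)^{-d},&z\text{ free},\\ \eta\theta,&z\text{ in a block}.\end{cases}\tag{3.3}$$
In the first case take the most likely higher cell. In the second take a live $z+w_i$. In particular, the chain is absorbed almost surely.

Let $z_0=0$ if that cell is live, and $z_0=z_K$ if $0\in K$. Assume $c_1\delta<1$. On $G_n$, Lemma 3.1 shows that each block has fewer than $s_0$ cells, and hence diameter at most $n/4$. If $0\in K$, the line $\mathbb Ze_1$ meets $N(K)$ on both sides of $0$. So in either case $\|z_0\|_\infty\le n/4$ on $G_n$. By (3.1),
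$$f(0)\le\operatorname{Prob}\big(\text{the chain from }z_0\text{ is absorbed at a cell }z\text{ with }z_1<n\big).\tag{3.4}$$

### 3.3 Spanning forests

**Lemma 3.3.** *There are $\eta,\delta_0>0$, depending only on $d$ and $R$, such that for $\delta=\delta_0/(1+\ln(1/\theta))$ we have $f(0)\le2^{1-s_0}$ on $G_n$.*

*Proof.* A *forest* $F$ assigns to each live $z\in\Lambda$ an arrow to a cell $F(z)$ with $q(z,F(z))>0$, in such a way that there are no cycles. Its weight is $W(F)=\prod_zq(z,F(z))$.

Call $F$ *failing* if its path $\gamma$ from $z_0$ ends at a cell with first coordinate below $n$. By the Markov chain tree theorem ([FW84, Chapter 6, Lemma 3.3], or [Wil96]), the right side of (3.4) equals
$$\sum_{F\text{ failing}}W(F)\Big/\sum_FW(F).\tag{3.5}$$

*Repairing a failing forest.* The procedure resembles Wilson's cycle popping. Let $S_0$ consist of the cells of $\gamma$ in $\Lambda$, together with all blocks that they meet. Given $S_j$, use the arrows $\pi$ on $S_j\cap\Lambda$ and the arrows $F$ elsewhere. If there is a cycle, obtain $S_{j+1}$ by adding the cells of one cycle and all blocks that they meet.

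Each such cycle meets $S_j$, because $F$ has no cycle. It also contains a new cell, because $\pi$ increases the first coordinate. The procedure therefore ends with a $\rho'$-connected set $S\ni z_0$ and a forest $F'$. The original forest is determined by $F'$, $S$ and the restriction $F|_{S\cap\Lambda}$.

*The set $S$ is large.* Let $g$ be the total change of the first coordinate along $\gamma$. If $\gamma$ leaves $\Lambda$ through the bottom, then $|S|\ge s_0$ and $g<0$. If it leaves through a side, then $|S|\ge8n$ and $g\le5n/4$. In both cases,
$$|S|\ge s_0,\qquad g\le|S|/4.$$
Let $m$ be the number of cells of $S$ that lie in blocks. Lemma 3.1 and the event $G_n$ give $m\le c_1\delta|S|$.

*Many arrows in $S$ are unlikely.* Put $\Delta(z)=F(z)_1-z_1$. Around a cycle the increments of the first coordinate sum to zero, and those of the $\pi$-arrows are positive. So $\Delta$ has nonpositive sum over the new cells of each cycle. Its sum along $\gamma$ is $g$.

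Every free cell of $S$ occurs in exactly one of these sums, and each block contributes to only one of them. In that sum at most one arrow ends at $z_K$, and its length is at most $\rho'|N(K)|$. All other arrows have length at most $\rho$. Consequently,
$$\sum_{z\in S\text{ free}}\Delta(z)\le|S|/4+(\rho+\rho')m.$$
If $k$ free cells of $S$ have $\Delta\le0$, the left side is at least $|S|-m-(\rho+1)k$. For small $\delta_0$ we obtain $k\ge|S|/(2\rho+2)$.

*Summation.* Fix $F'$ and $S$, with $|S|=s$. By (3.2) and (3.3), the failing forests that lead to this pair have total weight at most
$$W(F')\,(\eta\theta)^{-c_1\delta s}\,c_3^{-s}\,2^s\,\big((d+1)\eta\big)^{s/(2\rho+2)}.$$
The factor $2^s$ accounts for the choice of the $k$ cells. There are at most $c_4^s$ sets $S\ni z_0$ of size $s$ that are $\rho'$-connected.

First choose $\eta$ so that $4c_4c_3^{-1}((d+1)\eta)^{1/(2\rho+2)}\le1/2$. Then decrease $\delta_0$ so that $(\eta\theta)^{-c_1\delta}\le2$ for every $\theta\in(0,1)$. Summing over $S$ and $F'$ bounds (3.5) by $\sum_{s\ge s_0}2^{-s}$. ∎

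### 3.4 Proof of Proposition 2.2

Take $\varepsilon_0=c_2\delta_0^d$. Lemmas 3.2 and 3.3 give $\mathbb Ef(0)\le Ce^{-cn}$. Hence, for some $a\ge1$ and all $L$,
$$P_0\Big(\max_{j\le H_L}|X_j|>aL\Big)\le Ce^{-cL}.\tag{3.6}$$

Split the walk into stages $k=0,1,\dots$, where stage $k$ ends once the height has increased by $L+k$. Call the stage *regular* if it stays within distance $a(L+k)$ of its starting point. If all earlier stages are regular, stage $k$ starts within $a(L+k)^2$ of the origin. By the quenched Markov property, a union bound over starting points and (3.6), some stage is irregular with probability at most
$$\sum_{k\ge0}C(L+k)^{2d}e^{-c(L+k)}\le Ce^{-cL}.$$

Let $|l'-l|\le1/(2a)$. A regular stage increases $X\cdot l'$ by at least $L/2$. If all stages are regular, then $X\cdot l'\ge kL/2-a(L+k)$ throughout stage $k$. For $L>2a$ this bound is at least $-aL$ and tends to infinity with $k$. Therefore $P_0(A_l)=1$, and
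$$P_0\Big(\inf_jX_j\cdot l'<-aL\Big)\le Ce^{-cL}.$$
This implies $(T)|l$. ∎

## 4 Proof of Proposition 2.3 (Planar cells are good)

In this section $d=2$, (E) holds, $P_0(A_l)=1$, and $h$ runs through powers of two. Let $l^\perp$ be a unit vector orthogonal to $l$, and put
$$y_v(x)=x\cdot l^\perp-v\,t(x),\qquad v\in\mathbb R.$$
As in the zero–one law of Zerner and Merkl [ZM01], planarity enters through the fact that lattice paths which cross share a site. We use this twice. It first yields Gaussian lateral fluctuations without any moment assumption. At the end, it takes us from typical starting points to all starting points.

### 4.1 Regeneration and walls

A time $n\ge1$ is a *regeneration time* if $t(X_j)<t(X_n)\le t(X_k)$ for all $j<n\le k$. There are infinitely many such times. The translated pieces of the path between consecutive ones are i.i.d., and under $\hat P=P_0(\,\cdot\mid D=\infty)$ the initial piece has the same law. This is the construction of [SZ99], which needs only $p>0$, transience and freshness.

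The height $\xi$ of a piece satisfies
$$\hat E\xi\le1/p.\tag{4.1}$$
We recall Zerner's argument, in the form used in [Ope26a]. Under $\hat P$, the $i$-th strict height record is a regeneration time with probability $P_0(\text{this record precedes }D)\ge p$. By the law of large numbers, the mean number of records in a piece is at most $1/p$. Each record raises the maximum by at most one, which gives (4.1).

**Lemma 4.1 (Walls).** *Let $u\ge1$, $v\in\mathbb R$ and $s\ge2+2|v|$. Suppose that*
$$P_0\Big(H_{u+2}<D,\ \max_{n\le H_{u+2}}|y_v(X_n)|\le s\Big)\ge p/2.$$
*Then, with constants depending only on $p$,*
$$P_0\Big(\max_{n<H_u\wedge D}|y_v(X_n)|>\lambda s\Big)\le Ce^{-c\lambda}\qquad(\lambda>0).$$

*Proof.* Consider the disjoint strips $\Sigma_k=\{x:|y_v(x)-5ks|\le2s\}$, $k\ge1$. Choose lattice points $x_k$ with $t(x_k)\in[-2,0)$ and $|y_v(x_k)-5ks|\le s$. Put $f_k(x)=P_{x,\omega}(H_u<T_{\Sigma_k})$. A *wall* in $\Sigma_k$ is a lattice path inside $\Sigma_k$, from $x_k$ to $\{t\ge u\}$, along which $f_k\ge p/8$.

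The hypothesis gives $\mathbb Ef_k(x_k)\ge p/2$, so $f_k(x_k)\ge p/4$ with probability at least $p/4$. By the Markov property, paths that visit $\{f_k<p/8\}$ contribute at most $p/8$ to $f_k(x_k)$. Thus a wall exists with probability at least $p/4$, independently for different $k$.

To pass beyond $\Sigma_k$ before $H_u\wedge D$, the walk from $0$ must meet its wall, if there is one. From the first meeting point it reaches height $u$ inside $\Sigma_k$ with quenched probability at least $p/8$. Apply the Markov property at the successive walls, and then average. The probability of passing beyond $k$ strips is at most $(1-p^2/32)^k$. The same argument applies on the other side. ∎

### 4.2 Averaged fluctuations

**Lemma 4.2.** *There are $v\in\mathbb R$ and numbers $\sigma(h)>0$ with $\sigma(2h)/\sigma(h)\to\sqrt2$ for which the following hold, with $y=y_v$, under both $P_0$ and $\hat P$.*

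*(a) The process $Y^h(s)=y(X_{H_{sh}})/\sigma(h)$, $s\ge0$, converges in law, locally uniformly, to standard Brownian motion.*

*(b) For fixed $S$, the largest $t$-extent and the largest $y$-extent of the pieces begun by time $H_{Sh}$ are, in probability, $o(h)$ and $o(\sigma(h))$ respectively.*

By (b), the whole rescaled trajectory follows the graph of $Y^h$, up to an error that vanishes in probability.

*Proof.* For a piece started at the origin, let $Z(v)$ be the value of $y_v$ at its endpoint, and let $r(v)$ be the maximum of $|y_v|$ along it. Both are Lipschitz in $v$ with constant $\xi$. Write $\hat E_h[\,\cdot\,]=\hat E[\,\cdot\,;\xi\le h]$.

Lemma 4.1, with $u=h+1$, $v=0$ and $s$ large, gives $\hat E_hr(0)^4<\infty$. Define $v_h$ by $\hat E_hZ(v_h)=0$, and put
$$a_h=\big(h\hat E_hZ(v_h)^2\big)^{1/2},\qquad b_h=\big(h\hat E_hr(v_h)^4\big)^{1/4},\qquad s_h=a_h+b_h.$$

Choose orthogonal unit steps $e,e'$ with $t(e)>0$ and $t(e')\ge0$. The single step $e$ is a piece of positive probability. So is the step $e'$ if $t(e')>0$, and so is $e'$ followed by $e$ otherwise. These two pieces have different slopes, whence
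$$a_h\ge c\sqrt h\,(1+|v_h|).\tag{4.2}$$

With probability tending to one, the first $\lceil5h/\hat E\xi\rceil$ pieces reach height $4h+2$ and, by (4.1), each has height at most $h$. Apply Kolmogorov's inequality to the centred variables $Z(v_h)1_{\{\xi\le h\}}$, and Markov's inequality to $r(v_h)^41_{\{\xi\le h\}}$. For large $h$, it follows that these pieces stay in $\{|y_{v_h}|\le Cs_h\}$ with $\hat P$-probability at least $3/4$. Lemma 4.1 yields
$$\hat P\Big(\max_{n<H_{4h}}|y_{v_h}(X_n)|>\lambda s_h\Big)\le Ce^{-c\lambda}.\tag{4.3}$$

Let $\psi_h(\lambda)=\hat P(h<\xi\le2h,\ r(v_h)>2\lambda s_h)$. For $i\le ch$, consider the event that the first $i-1$ pieces have total height at most $h$ and the $i$-th piece is of this type. These events are disjoint. Each has probability at least $\psi_h(\lambda)/2$ if $c$ is small, and each implies the event in (4.3). Therefore
$$h\psi_h(\lambda)\le\min\{Ce^{-c\lambda},\ h\hat P(\xi>h)\}.$$
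The second entry tends to zero by (4.1). Dominated convergence gives
$$h\hat E\big[r(v_h)^k;\ h<\xi\le2h\big]=o(s_h^k),\qquad k=1,2,4.\tag{4.4}$$

The case $k=1$ gives $|v_{2h}-v_h|=o(s_h/h)$. Also $(h\hat E_{2h}\xi^k)^{1/k}\le Ch$ by (4.1). Hence (4.4) and Minkowski's inequality imply
$$a_{2h}=2^{1/2}a_h+o(s_h),\qquad b_{2h}=2^{1/4}b_h+o(s_h).\tag{4.5}$$

If $b_h>a_h$ for all large $h$, then (4.5) gives $b_h\le h^{1/4+o(1)}$, contradicting (4.2). So $b_h\le a_h$ for arbitrarily large $h$. Whenever $b_h\le a_h$, (4.5) gives
$$b_{2h}/a_{2h}\le2^{-1/4}b_h/a_h+o(1).$$
It follows that $b_h/a_h\to0$ and $a_{2h}/a_h\to\sqrt2$. Summing the increments of $v_h$ shows that $v_h$ has a limit $v$, with $|v-v_h|=o(a_h/h)$.

The relation $b_h/a_h\to0$ is Lyapunov's condition for the triangular array $Z(v_h)1_{\{\xi\le h\}}/a_h$. It also shows that the largest $r(v_h)$ among $O(h)$ pieces is $o(a_h)$ in probability. Replacing $v_h$ by $v$ changes positions of height $O(h)$ by $o(a_h)$. The functional central limit theorem for triangular arrays and the law of large numbers for $\xi$ now give the lemma, with $\sigma(h)=a_h/(\hat E\xi)^{1/2}$. Under $P_0$, the initial piece is almost surely finite and so is negligible. ∎

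### 4.3 Quenched fluctuations

We compare two walks in one environment, following the second moment method of [BS02]. Under (UE), a comparison of this kind along selected scales appears in [Ope26a]. There, as here, the point is to exclude time spent on the diagonal.

Let $X,X'$ start at $0$ and be independent given $\omega$. For an integer $u\ge0$, let $\mathcal G_u$ be generated by the rows in $\{t<u\}$ and by the two paths up to their first visits $H_u,H_u'$ to $\{t\ge u\}$. Given $\mathcal G_u$, this half-plane is fresh. The same holds at finite stopping levels. Put
$$\Delta_u=y(X_{H_u})-y(X'_{H'_u}).$$

**Lemma 4.3 (Separation).** *For all large $h$ and every finite stopping level $u$,*
$$E\big[\inf\{k\ge0:|\Delta_{u+k}|\ge\sigma(h)\}\ \big|\ \mathcal G_u\big]\le Ch.$$

*Proof.* Let $m(h)$ be the smallest deterministic bound for the left side that is valid for all $u$. It is finite. Indeed, let the two walks repeat the two pieces used for (4.2), with the walk of larger $y$ using the piece of larger slope. This separates them by $\sigma(h)$ within a bounded number of levels. By freshness and (E), its conditional probability has a positive lower bound depending only on $h$ and $\mathbb P$.

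Fix a large power of two $A$. At a level $u$ with $|\Delta_u|\ge\sigma(h)$, say with $\Delta_u>0$, begin a *trial*. Abort it at the first level by which one of the following has happened:

- one of the walks has gone below its height at the start of the trial;
- the two trajectories since that start have met;
- $\Delta$ has decreased by $\sigma(h)/2$ from $\Delta_u$.

Otherwise end the trial at level $u+Ah$. It *succeeds* if it is not aborted and $\Delta_{u+Ah}\ge\sigma(Ah)$.

A pair of disjoint paths in the fresh half-plane has the same probability as for two independent averaged walks. For independent walks, Lemma 4.2 shows that the rescaled increments of $\Delta$ converge to $\sqrt2B$, with $B$ a Brownian motion. This remains true on conditioning both walks never to backtrack, an event of probability $p^2$. By Lemma 4.2(b), their trajectories are disjoint with probability tending to one when the limiting graphs stay apart.

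Hence, for $h\ge h_0(A)$ and uniformly in the past, the success probability is at least
$$\tfrac12p^2\,P\Big(\inf_{[0,A]}\sqrt2B>-\tfrac25,\ \sqrt2B_A>2\sqrt A\Big)\ge cA^{-1/2}.$$
Likewise, the mean number of levels used by a trial is at most
$$2h\int_0^AP\Big(\inf_{[0,s]}\sqrt2B\ge-\tfrac12\Big)\,ds\le C\sqrt A\,h.$$
These constants do not depend on $A$.

Alternate between waiting for separation $\sigma(h)$ and making a trial, until a trial succeeds. This gives
$$m(Ah)\le C\sqrt A\,\big(m(h)+\sqrt A\,h\big).$$
Choose $A$ with $C\sqrt A\le A/2$. Then $m(Ah)/(Ah)\le m(h)/(2h)+C$, so $m(h)/h$ is bounded. ∎

**Lemma 4.4.** *The law of $Y^h$ under $P_{0,\omega}$ converges weakly to Wiener measure, in $\mathbb P$-probability.*

*Proof.* Let $(B,B')$ be a subsequential limit of the averaged law of $(Y^h,Y'^h)$. It suffices to show that $B$ and $B'$ are independent. Indeed, for bounded continuous $F$, the variance of $E_{0,\omega}F(Y^h)$ then tends to zero.

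*Both coordinates are Brownian motions in their joint filtration.* Fix $s$ and let $u=\lceil sh\rceil$. After its first regeneration time at or after $H_u$, the translated path $X$ has law $\hat P$ and is independent of $\mathcal G_u$. The part between $H_u$ and this time is negligible by Lemma 4.2(b). Thus the conditional law of $Y^h(s+\cdot)-Y^h(s)$ given $\mathcal G_u$ converges in probability to Wiener measure. The same holds for $Y'^h$, which proves the claim.

*Their covariation is carried by $\{B=B'\}$.* Fix $a>0$ and suppose that $|\Delta_u|>3a\sigma(h)$. Stop each continuation once its lateral displacement exceeds $a\sigma(h)$. The stopped continuations use disjoint sets of rows, so they are independent given $\mathcal G_u$.

In the limit, on $\{|B_s-B'_s|>3a\}$, the increments of $B$ and $B'$ stopped on leaving $(-a,a)$ are therefore conditionally independent. So $\langle B,B'\rangle$ is constant from time $s$ until the first of these exits. As $s$ and $a$ range over the positive rationals, the interiors of these intervals cover $\{s:B_s\ne B'_s\}$.

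*The set $\{s:B_s=B'_s\}$ is Lebesgue null.* Fix $S$ and $\delta=2^{-k}$. Put $h'=\delta^2h$, so that $\sigma(h')\sim\delta\sigma(h)$. Let $\alpha_1=0$. Let $\beta_i$ be the first level from $\alpha_i$ on with $|\Delta|\ge\sigma(h')$, and let $\alpha_{i+1}$ be the next level with $|\Delta|\le\sigma(h')/2$. All levels with $|\Delta|\le\sigma(h')/2$ lie in the intervals $[\alpha_i,\beta_i)$. By Lemma 4.3,
$$E\sum_{i\le N}(\beta_i-\alpha_i)\le CN\delta^2h.$$
The downcrossing inequality for the submartingale $|B-B'|$ and the interval $[2\delta/3,5\delta/6]$ gives, along our subsequence,
$$\limsup_hP(\alpha_{N+1}\le Sh)\le C_S/(\delta N).$$
Take $N=\lceil\delta^{-3/2}\rceil$. Markov's inequality yields
$$P\Big(\operatorname{Leb}\{s\le S:|B_s-B'_s|<\delta/3\}>\delta^{1/4}\Big)\le C\delta^{1/4}+C_S\delta^{1/2}.$$
Letting $\delta\to0$ proves the claim.

By the Kunita–Watanabe inequality, $d\langle B,B'\rangle$ is absolutely continuous with respect to Lebesgue measure. It therefore vanishes. Lévy's characterisation shows that $B$ and $B'$ are independent. ∎

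### 4.4 Proof of Proposition 2.3

We surround each cell by a loop on which the required bounds hold, and then apply the maximum principle. For $A\ge1$, chosen below, put
$$\Phi_hx=\big(t(x)/h,\ y(x)/(A\sigma(h))\big).$$
This map is admissible for large $h$. Fix $z$ and use the coordinates $\Phi_hx-z$, in which the cell is $[0,1)^2$. We call the first coordinate the height. Let $x_0$ be a lattice point nearest to $(-1,\frac12)$. All estimates below are uniform in $z$, by translation invariance.

*Two tubes.* Fix $i\in\{1,2\}$. Define $\varphi_\pm$ by linear interpolation between the following values:
$$\varphi_\pm(s)=\begin{cases}\frac12,&s\le-1,\\ \frac12\pm1,&-\frac12\le s\le\frac98,\\ \frac12\mp1,&s=\frac54,\\ i-\frac12,&s\ge\frac32.\end{cases}$$
Let $E_\pm$ be the event that, until it reaches height $2$, the walk from $x_0$ stays within lateral distance $1/8$ of the graph of $\varphi_\pm$ and never falls $1/100$ below its maximal height.

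In these coordinates the limiting lateral motion is $B/A$. By the Cameron–Martin formula, it stays within $1/10$ of any one of these profiles with probability at least $e^{-C_0A^2}$, where $C_0$ is an absolute constant. Set $\theta=\frac14e^{-C_0A^2}$, and fix an integer $R\ge3$ with $(R-1)^2/6\ge C_0+1$.

Let $g(x)$ be the quenched probability, from $x$, of leaving $V_z$ before reaching height $2$. Let $g_i(x)$ be the quenched probability of hitting the part of $C_{z+w_i}$ of height at least $3/2$ before leaving $V_z$. We have
$$P\Big(\sup_{[0,3]}|B|\ge(R-1)A\Big)\le2e^{-(C_0+1)A^2}.$$
Choose $A$ with $16e^{-A^2}\le\eta$. By Lemmas 4.4 and 4.2(b), with $\mathbb P$-probability tending to one,
$$P_{x_0,\omega}(E_\pm)\ge2\theta,\qquad g(x_0)\le4e^{-(C_0+1)A^2}\le\eta\theta.\tag{4.6}$$
Assume (4.6) for both values of $i$. We show that $z$ is good.

*Paths on which the bounds hold.* By the maximal inequality for the martingale $g(X_n)$, the walk visits $\{g>\eta\}$ before reaching height $2$ or leaving $V_z$ with probability at most $\theta$. So each of $E_+$ and $E_-$ contains a path on which $g\le\eta$ until it first reaches height $5/4$.

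Each path in $E_\pm$ hits the target of $g_i$ after first reaching height $5/4$. By the Markov property, those which visit $\{g_i<\theta\}$ by the time they reach that height have total probability at most $\theta$. So each of $E_+$ and $E_-$ also contains a path on which $g_i\ge\theta$ until then.

*The loop.* Take any paths $\gamma_+\in E_+$ and $\gamma_-\in E_-$, stopped on reaching height $5/4$. They exchange their lateral order across the band between heights $9/8$ and $5/4$. They therefore share a site of height greater than $1.1$.

Their portions from $x_0$ to this site form a closed loop. Between heights $0$ and $1$, the path $\gamma_+$ lies on one side of the cell and $\gamma_-$ on the other. So the loop has winding number $\pm1$ around every point of the cell. Consequently, every lattice path from $C_z$ meets the loop before leaving $V_z\cap\{\text{height}<1.4\}$.

Both $g$ and $g_i$ are harmonic on this finite set, which the walk leaves almost surely. Optional stopping at the loop made from the first pair of paths gives $g\le\eta$ on $C_z$. The second pair gives $g_i\ge\theta$ on $C_z$. These bounds imply (2.1) and (2.2). Since $A$ and $\theta$ do not depend on $h$, the proposition follows. ∎
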